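\documentclass[a4paper,11pt]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\dep}{depth}
\setlist[enumerate]{label=\textup{(\roman*)}}

\title{Coxeter groups, Helly groups, and cocompact cubulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
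A group is \emph{Helly} if it acts geometrically on a graph in which pairwise intersecting balls always have a common vertex. Groups acting geometrically on CAT(0) cube complexes are basic examples. We prove that every finitely generated Coxeter group is virtually the fundamental group of a compact special cube complex. In particular, all such groups are virtually Helly. We also decide when the passage to a subgroup is needed. For a Coxeter group, the properties of being cocompactly cubulated, Helly, coarsely Helly and coarsely injective coincide, and can be read off the Coxeter diagram. This completes the proof of a conjecture of Azuelos and Hagen. On the way we show that a Coxeter group acts cocompactly on the part of its Niblo--Reeves complex that is not deep in the convex hull of an affine parabolic subgroup.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

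A connected graph is \emph{Helly} if every family of pairwise intersecting balls has a common vertex. It is \emph{coarsely Helly} if a common vertex exists once all radii are increased by a fixed constant. A group acting geometrically on such a graph is called \emph{Helly}, respectively \emph{coarsely Helly}. A geodesic space whose closed balls have the Helly property is \emph{injective}, and a group with a metrically proper cobounded action on such a space is \emph{coarsely injective}. Finally, a group is \emph{cocompactly cubulated} if it acts geometrically on a CAT(0) cube complex. By \cite{CCGHO},
\begin{equation}\label{eq:chain}
\text{cocompactly cubulated}\Rightarrow\text{Helly}\Rightarrow\text{coarsely Helly}\Rightarrow\text{coarsely injective}.
\end{equation}

All Coxeter groups in this paper are finitely generated. By an \emph{affine subgroup} of a Coxeter group we mean a parabolic subgroup that is irreducible affine of rank at least $3$.

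Chalopin, Chepoi, Genevois, Hirai and Osajda \cite{CCGHO} asked whether Coxeter groups are Helly, or at least virtually so. Hoda \cite{Hoda} showed that the $(3,3,3)$ triangle group is not Helly. Our two main theorems settle the question in full.

\begin{thm}[Virtual Hellyness of Coxeter Groups]\label{thm:virtual}
Every Coxeter group has a finite index subgroup that is the fundamental group of a compact special cube complex. In particular, every Coxeter group is virtually cocompactly cubulated and virtually Helly.
\end{thm}

\begin{thm}[Classification of Helly Coxeter Groups]\label{thm:class}
For a Coxeter group $W$, the following are equivalent.
\begin{enumerate}
\item $W$ is cocompactly cubulated.
\item $W$ is Helly.
\item $W$ is coarsely Helly.
\item $W$ is coarsely injective.
\item Every affine subgroup of $W$ is of type $\widetilde A_3$, $\widetilde B_n$, $\widetilde C_n$ or $\widetilde D_n$.
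\end{enumerate}
\end{thm}

Niblo and Reeves \cite{NR} built a proper action of any Coxeter group $W$ on a CAT(0) cube complex $X$, and Haglund and Wise \cite{HW10} proved that this action is virtually special. However, it is cocompact exactly when $W$ has no affine subgroups \cite{CM,Cap}. For affine $W$, Theorem~\ref{thm:class} is contained in the work of Hagen \cite{Hagen} and Hoda \cite{Hoda} on crystallographic groups. Osajda and Valiunas \cite{OV} proved that a group hyperbolic relative to Helly subgroups is Helly. This gives virtual Hellyness of those Coxeter groups that are hyperbolic relative to virtually abelian subgroups; see \cite{HrW,Wise} for cubulations in that setting. A general Coxeter group need not be relatively hyperbolic at all.

The strongest earlier result for all Coxeter groups is due to Cashen, Chu and Tao \cite{CCT}. They show that Coxeter groups are virtually hierarchically hyperbolic, and hence virtually coarsely injective. These properties do not imply Hellyness in general \cite{HV}. They also determine which Coxeter groups are hierarchically hyperbolic, and deduce that the cocompactly cubulated ones are. Azuelos and Hagen \cite{AH} had conjectured this implication together with its converse. As hierarchically hyperbolic groups are coarsely injective \cite{HHP}, Theorem~\ref{thm:class} supplies the converse.

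\begin{cor}[The Azuelos--Hagen Conjecture]
A Coxeter group is a hierarchically hyperbolic group if and only if it is cocompactly cubulated.
\end{cor}

Compactness in Theorem~\ref{thm:virtual} also has algebraic consequences. By \cite{HW08}, every Coxeter group has a finite index subgroup that is a virtual retract of a right-angled Artin group. By \cite{Min}, this subgroup is hereditarily conjugacy separable.

\medskip

The proofs begin by locating the failure of cocompactness in $X$. For an affine subgroup $F$, let $d_F(x,y)$ count the hyperplanes that separate $x$ from $y$ and correspond to reflections in $F$. View $W$ as a set of vertices of $X$, and put $\dep_F(x)=\min_{w\in W}d_F(x,w)$. The next statement is a relative form of the cocompactness theorem of \cite{CM,Cap}.

\begin{thm}[Cocompactness at Bounded Depth]\label{thm:depth}
For every $r\geq0$, the group $W$ has finitely many orbits on the set $X_r$ of vertices $x$ such that $\dep_F(x)\leq r$ for all affine subgroups $F$.
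\end{thm}

The obstacle is thus that the reflections of an affine subgroup cut its Euclidean space in too many directions. We remove an unwanted direction by merging a hyperplane with a tree-like family of its translates. This step adapts the idea behind combination theorems for cusps \cite{BC,MP} to a setting with no hyperbolicity. In types $\widetilde A_3$ and $\widetilde D_n$ the directions we need do not come from reflections. We produce them with the canonical completion of \cite{HW08}, in the `imitator' form used by Shepherd \cite{She}. The same device, applied after wrapping up the deep parts of $X$, gives specialness.

Theorem~\ref{thm:depth} is proved in Section~\ref{sec:depth}, and the new walls are built in Section~\ref{sec:walls}. Section~\ref{sec:cub} contains the proofs of Theorem~\ref{thm:virtual} and of the implication (v)$\Rightarrow$(i) in Theorem~\ref{thm:class}. The implication (iv)$\Rightarrow$(v) is proved in Section~\ref{sec:converse}; the remaining ones are \eqref{eq:chain}.

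\section{Preliminaries}

\subsection{Cube complexes}

We give the vertex set of a CAT(0) cube complex the combinatorial metric $d$. A hyperplane \emph{crosses} a subcomplex if it is dual to one of its edges, and its \emph{carrier} is the union of the cubes it crosses. Two distinct hyperplanes \emph{osculate} if they do not cross but are dual to edges with a common vertex. The \emph{star} of a vertex is the union of the cubes containing it. We use the following facts freely; see \cite{Sag,Rol,HW08,Wise}.

Carriers are convex, and so is the union of the stars of the vertices of a convex subcomplex. A connected subcomplex and its convex hull are crossed by the same hyperplanes. Finitely many pairwise intersecting convex subcomplexes have a common vertex, and two disjoint ones are separated by a hyperplane. Each vertex $x$ has a \emph{gate} in a convex subcomplex $P$, separated from $x$ by exactly the hyperplanes separating $x$ from $P$. If $Y$ is convex and meets $P$, then the gates of its vertices form $Y\cap P$. A maximal cube is determined by the hyperplanes crossing it. A local isometry from a connected non-positively curved cube complex to a CAT(0) one is an embedding with convex image.

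Suppose that $\Gamma$ acts freely on a CAT(0) cube complex. The quotient is \emph{special} provided that no element swaps the sides of a hyperplane, no hyperplane crosses or osculates one of its translates, and no hyperplane crosses a translate of a hyperplane it osculates.

\subsection{Roots and the Niblo--Reeves complex}

Fix a Coxeter system $(W,S)$ with $S$ finite. On the real vector space with basis $\{\alpha_s\}_{s\in S}$ define a symmetric form by $B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$ if $m_{st}<\infty$, and $B(\alpha_s,\alpha_t)=-2$ otherwise. The value $-2$ makes the form non-degenerate for infinite dihedral parabolic subgroups. The group $W$ acts by $s(v)=v-2B(v,\alpha_s)\alpha_s$, and the \emph{roots} are the images of the basis vectors. The \emph{height} of $v=\sum c_s\alpha_s$ is $|v|=\sum|c_s|$.

The usual theory applies to this representation; see \cite[Section~1]{Kra}. Each root is positive or negative and has connected support, and the roots supported in $J\subseteq S$ are the roots of $W_J$. There are finitely many roots of bounded height. By induction on height, the non-zero coefficients of a positive root are at least $1$. Pairs of opposite roots correspond to reflections. Two distinct reflections generate a finite group if and only if their roots satisfy $|B(\alpha,\beta)|<1$. The values of $B$ arising in this way form a finite symmetric set $\cC$.

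\begin{thm}[Niblo--Reeves \cite{NR}]
The group $W$ acts properly on a locally finite, finite-dimensional CAT(0) cube complex $X$, which contains the Cayley graph of $(W,S)$ equivariantly and isometrically. Its hyperplanes correspond to the reflections, and two of them cross if and only if the two reflections generate a finite group.
\end{thm}

We write $\nu=\dim X$ and call the vertices in $W\subseteq X$ \emph{chambers}.

\subsection{Affine subgroups}

Let $\cF$ be the set of affine subgroups of $W$. It consists of finitely many conjugacy classes. Let $F=wW_Jw^{-1}\in\cF$, let $J^\perp$ be the set of generators commuting with all of $J$, and put $F^\perp=wW_{J^\perp}w^{-1}$. Write $\Phi_F$ and $\Phi_F^\perp$ for the sets of roots of $F$ and $F^\perp$.

The radical of $B$ on the span of $\{\alpha_s\}_{s\in J}$ is spanned by a positive vector $\delta_J$. We have $B(\delta_J,\alpha_s)\leq0$ for all $s\in S$, with equality exactly when $s\in J\cup J^\perp$. Put $\delta_F=w\delta_J$. It follows that, for some $\epsilon>0$ depending only on $W$, every root $\beta$ satisfies
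\begin{equation}\label{eq:gap}
B(\delta_F,\beta)=0\ \text{ if }\beta\in\Phi_F\cup\Phi_F^\perp,\qquad |B(\delta_F,\beta)|\geq\epsilon\ \text{ otherwise}.
\end{equation}

A hyperplane \emph{belongs to} $F$ if its reflection does. These hyperplanes fall into $k=k_F$ \emph{families} of parallel ones, and hyperplanes from different families cross. The roots of the $j$-th family are, in order, $\pm(\beta_j+i\delta_j)$ for $i\in\Z$, where $\delta_j$ is a non-zero multiple of $\delta_F$.

Let $P_F$ be the convex hull of $wW_{J\cup J^\perp}$ in $X$. It is crossed by exactly the hyperplanes of $F$ and of $F^\perp$, so it splits as $\Z^k\times P_F^\perp$, where $\Z^k$ stands for the standard cubulation of $\mathbb R^k$. We call the subcomplexes $\Z^k\times\{\text{vertex}\}$ the \emph{$F$-fibres}. Composing the gate map with projection gives $\pi_F\colon X\to\Z^k$, and $d_F(x,y)=d(\pi_Fx,\pi_Fy)$. By Lemma~\ref{lem:affine}(i) below, $P_F$ has no parallel copy, so it depends only on $F$. Consequently the normaliser of $F$ is $N_F=F\times F^\perp$.

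The translation subgroup $\Lambda_F\leq F$ acts trivially on $P_F^\perp$, and faithfully by translations on $\Z^k$. We regard it as a subgroup of $\Z^k$. It has finitely many orbits on $\pi_F(W)=\pi_F(W\cap P_F)$, and no coordinate vanishes on it.

The following lemma is close to results of Caprace \cite{Cap} on parallel walls.

\begin{lem}\label{lem:affine}
There is $L\geq1$ such that the following hold for all distinct $F,F'\in\cF$.
\begin{enumerate}
\item If a hyperplane does not cross $P_F$, then the union of its carrier with its half-space away from $P_F$ has $\pi_F$-image of diameter at most $L$.
\item No two parallel hyperplanes belong to both $F$ and $F'$, and the $\pi_F$-image of an $F'$-fibre has diameter at most $L$. Moreover, either $F$ and $F'$ are \emph{orthogonal}, meaning that $\Phi_{F'}\subseteq\Phi_F^\perp$, or $\diam\pi_F(P_{F'})\leq L$.
\item Each vertex lies in $P_F$ for only finitely many $F$.
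\item If $Y$ is convex, then $\pi_F(Y)$ is a \emph{box}, that is, a product of intervals. If its diameter exceeds $L$, then $Y\cap P_F$ is the product of $\pi_F(Y)$ with a non-empty subcomplex of $P_F^\perp$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\beta$ be a root of the given hyperplane $\mu$. By \eqref{eq:gap}, the inequality $|B(\beta,\beta_j+i\delta_j)|<1$ holds for boundedly many pairs $(i,j)$. So $\mu$ crosses at most $L$ hyperplanes of $F$, where we may take $L\geq k_F$ for all $F$. Any hyperplane of $F$ crossing the union in question must cross $\mu$.

(ii) If two parallel hyperplanes belong to both groups, then $\delta_F$ and $\delta_{F'}$ are proportional, so $\Phi_F\cup\Phi_F^\perp=\Phi_{F'}\cup\Phi_{F'}^\perp$. The sets $\Phi_F$ and $\Phi_{F'}$ are irreducible components of this set and they meet, so $F=F'$. Now suppose that $\diam\pi_F(P_{F'})>L$. Then two parallel hyperplanes of $F$ cross $P_{F'}$. They do not cross each other and do not both belong to $F'$, so their roots lie in $\Phi_{F'}^\perp$. Hence $\Phi_{F'}$ is orthogonal to $\delta_F$. Being irreducible and not contained in $\Phi_F$, it lies in $\Phi_F^\perp$.

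(iii) If $x\in P_F$, then two parallel hyperplanes of $F$ are dual to edges at $x$. They determine $F$ by (ii).

(iv) By (i), no hyperplane separates $Y$ from $P_F$ when the diameter exceeds $L$. The rest holds for convex subcomplexes of any product.
\end{proof}

Let $\cD\subseteq\cF$ consist of pairwise orthogonal subgroups, and let $x$ be a vertex of $P_\cD=\bigcap_{F\in\cD}P_F$. Then $|\cD|\leq\nu$, and $\prod_{F\in\cD}\Z^{k_F}$ is a direct factor of $P_\cD$. We refer to changing the coordinates of $x$ in this factor as \emph{sliding $x$ along $\cD$}.

\begin{lem}\label{lem:slide}
\begin{enumerate}
\item If $\dep_F(x)>L$, then $x\in P_F$. The subgroups $F$ with $\dep_F(x)>L$ are pairwise orthogonal.
\item Let $x'$ be obtained by sliding $x$ along $\cD$, and let $F\notin\cD$. Then either $\pi_F(x')=\pi_F(x)$, or each of $d_F(x,x')$, $\dep_F(x)$ and $\dep_F(x')$ is at most $L$.
\end{enumerate}
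\end{lem}

\begin{proof}
Every half-space and every $P_{F'}$ contains a chamber. So (i) follows from Lemma~\ref{lem:affine}(i) and (ii). In (ii), the first alternative holds if $F$ is orthogonal to all members of $\cD$, and the second holds otherwise.
\end{proof}

\section{Cocompactness at bounded depth}\label{sec:depth}

We first prove Theorem~\ref{thm:depth}. We then draw two tools from it: a finite labelling of the hyperplanes, and a way of pushing any vertex to bounded depth.

\subsection{Pairwise crossing hyperplanes}

Call a set of roots \emph{irreducible} if it is not the union of two non-empty mutually orthogonal subsets.

\begin{lem}\label{lem:gram}
There is a constant $C$ with the following property. Let $\{\gamma_1,\dots,\gamma_l\}$ be an irreducible set of roots of distinct pairwise crossing hyperplanes, not contained in $\Phi_F$ for any $F\in\cF$. Then $\sum_i|w\gamma_i|\leq C$ for some $w\in W$.
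\end{lem}

\begin{proof}
Suppose not. Then there is a sequence of such sets, each of least total height in its orbit, whose total heights tend to infinity. We suppress the index of the sequence. Take the $\gamma_i$ positive and put $v=\sum\gamma_i$. Then $|v|\to\infty$, while $|B(v,v)|\leq\nu^2$.

For $s\in S$ we have $|s\gamma_i|=|\gamma_i|-2B(\gamma_i,\alpha_s)$ unless $\gamma_i=\alpha_s$, in which case the left side is larger by $2$. Minimality therefore gives $B(v,\alpha_s)\leq1$.

Pass to a subsequence so that $v/|v|\to u$. Then $u\geq0$, $B(u,\alpha_s)\leq0$ for all $s$, and $B(u,u)=0$. Hence $B(u,\alpha_s)=0$ for $s$ in the support of $u$. Let $J$ be a component of this support. By the Perron--Frobenius theorem, $B$ is positive semi-definite and degenerate on the span of $\{\alpha_s\}_{s\in J}$. So $J$ has no label $\infty$, and $F=W_J$ lies in $\cF$. Thus $u$ is a positive combination of vectors $\delta_J$.

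For each of these $J$ and each $i$ we have $B(\gamma_i,\delta_J)\leq0$. Suppose that equality holds for some $J$ and all $i$. Then all $\gamma_i$ lie in $\Phi_F\cup\Phi_F^\perp$. Far along the sequence the support of $v$ meets $J$, so one of them lies in $\Phi_F$. By irreducibility they all do, which is excluded. Hence \eqref{eq:gap} gives $B(v,u)\leq-\epsilon'$ for a fixed $\epsilon'>0$.

Now write $v=tu+v'$ with $v'\geq0$, $t/|v|\to1$ and $|v'|/|v|\to0$. Then
\[
B(v,v)=tB(v,u)+B(v,v')\leq-\epsilon't+|v'|\longrightarrow-\infty,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
Let $x\in X_r$, and take a maximal cube containing $x$. Split the roots of its hyperplanes into mutually orthogonal irreducible sets, and let $I_1,\dots,I_l$ be the corresponding sets of reflections.

Each $I_i$ is conjugate into a finite subset of $W$ depending only on $r$. If $I_i$ lies in no affine subgroup, this is Lemma~\ref{lem:gram}. If $I_i\subseteq F$, we may translate so that $F=W_J$ and $d_F(x,1)\leq r$. The hyperplanes of $I_i$ are dual to edges of $\Z^k$ at $\pi_F(x)$, which leaves finitely many possibilities.

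The group $W$ acts geometrically on its Davis complex $\Sigma$, which is CAT(0) \cite{Dav}. So there is $C=C(r)$ such that the set $\Sigma_i$ of points moved at most $C$ by all elements of $I_i$ is non-empty. It is closed, convex, and invariant under $I_j$ for $j\neq i$. Nearest point projection to $\Sigma_i$ is $1$-Lipschitz and commutes with $I_j$, so it maps $\Sigma_j$ into itself. Projecting successively, we find a point in $\bigcap_i\Sigma_i$. Hence $\bigcup_iI_i$ is conjugate into a finite set depending only on $r$. Thus the maximal cubes meeting $X_r$ fall into finitely many orbits.
\end{proof}

Say that a hyperplane \emph{borders} $P_F$ \emph{at} $x$ if it is dual to an edge whose only endpoint in $P_F$ is $x$. Such a hyperplane does not cross $P_F$.

\begin{cor}\label{cor:pairs}
There are finitely many $W$-orbits of pairs of osculating hyperplanes, and finitely many $W$-orbits of pairs $(F,\mu)$ such that $\mu$ borders $P_F$.
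\end{cor}

\begin{proof}
Let $x$ be a vertex at which the pair occurs, and let $\cD=\{F':\dep_{F'}(x)>L+1\}$. By Lemma~\ref{lem:slide}, all edges at $x$ lie in $P_\cD$, and we can slide $x$ along $\cD$ to a vertex $x'\in X_{L+1}$.

If one of two osculating hyperplanes belongs to some $F'\in\cD$, then they are consecutive in a family of $F'$. There are finitely many orbits of such pairs. Otherwise both are dual to edges at $x'$. For a pair $(F,\mu)$, each $F'\in\cD$ is equal or orthogonal to $F$ by Lemma~\ref{lem:affine}(ii). So $x'\in P_F$, and $\mu$ belongs to no member of $\cD$, whence $\mu$ borders $P_F$ at $x'$. Now apply Theorem~\ref{thm:depth}, local finiteness and Lemma~\ref{lem:affine}(iii).
\end{proof}

\subsection{Labels}

The labelling below recovers the virtual specialness of $X$, due to Haglund and Wise \cite{HW10}, in the form that we need.

Let $R$ be the ring generated by the numbers $2B(\alpha_s,\alpha_t)$. It is an order in a number field, and the roots have coefficients in $R$. A non-zero element of $R$ lies in finitely many maximal ideals, and $W$ has finitely many conjugacy classes of torsion elements. So by Corollary~\ref{cor:pairs} and \eqref{eq:gap} we can fix a maximal ideal $\fp$, of residue characteristic $p>\max\{2,|\cC|\}$, with the following properties, where congruences are modulo $\fp$.
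\begin{itemize}
\item The kernel $W_0$ of the action of $W$ on $(R/\fp)^S$ is torsion-free.
\item The number $2$ is congruent to no element of $2\cC$.
\item If $\alpha,\beta$ are roots of osculating hyperplanes, then $\alpha\not\equiv\pm\beta$, and $2B(\alpha,\beta)$ is congruent to no element of $2\cC$.
\item If $\beta$ is a root of a hyperplane bordering $P_F$, then $2B(\beta,\delta_j)\not\equiv0$ for every family $j$ of $F$.
\end{itemize}
The \emph{label} of a hyperplane, and of its dual edges, is its pair of roots taken modulo $\fp$. Labels are preserved by the finite index normal subgroup $W_0$, which acts freely on the vertices of $X$. Two labels \emph{commute} if they are carried by some pair of crossing hyperplanes.

\begin{lem}\label{lem:labels}
\begin{enumerate}
\item Distinct edges at a vertex have distinct labels, and they span a square if their labels commute.
\item Along a family of $F\in\cF$, two hyperplanes have the same label if and only if their positions agree modulo $p$. No two labels of the family commute.
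\item If $\mu$ borders $P_F$, then its label is not carried by any hyperplane crossing $P_F$, and it commutes with at most $|\cC|$ labels of each family of $F$.
\item No element of $W_0$ swaps the sides of a hyperplane or takes $F$ to a subgroup orthogonal to $F$. The group $W_0\cap N_F$ acts on $\Z^k$ by translations from $\Lambda_F$.
\end{enumerate}
\end{lem}

\begin{proof}
Roots with commuting labels have $2B(\alpha,\beta)$ congruent to an element of $2\cC$. Roots whose labels are equal, or occur in one family, have $2B(\alpha,\beta)\equiv\pm2$. Also $2\not\equiv-2$, and $\delta_j\not\equiv0$ because consecutive hyperplanes of a family osculate. This gives (i) and (ii).

For (iii), let $\beta$ be a root of $\mu$. The roots of hyperplanes crossing $P_F$ are orthogonal to $\delta_j$, whereas $2B(\beta,\delta_j)\not\equiv0$. For the same reason, $2B(\beta,\beta_j+i\delta_j)$ takes $p$ distinct values modulo $\fp$.

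For (iv), let $g\in W_0$. For any root $\alpha$ we have $2B(\alpha,g\alpha)\equiv2$, so $g\alpha\neq-\alpha$ and the hyperplanes of $\alpha$ and $g\alpha$ do not cross. If $g\in N_F$, it therefore preserves each family of $F$ together with its orientation.
\end{proof}

\subsection{Reduction}\label{ssec:red}

For each $F\in\cF$ we \emph{select} some of the $k$ coordinates, so that they form a basis of the dual of $\Lambda_F\otimes\Q$. By Lemma~\ref{lem:labels}(iv), this can be done $W_0$-invariantly.

\begin{defn}
Let $Y$ be a convex subcomplex containing a chamber. It is \emph{full} if there is $r$ such that every box $\pi_F(Y)$ of diameter greater than $r$ equals $\Z^k$. It is \emph{admissible} if there is $r$ such that every such box has all its unselected sides equal to $\Z$.
\end{defn}

Fix $r\geq L$. Given $F$, put the origin of $\Z^k$ at a point of $\pi_F(W)$. Each $y\in\Z^k$ is uniquely $\lambda+z$, where $\lambda\in\Lambda_F\otimes\Q$ and the selected coordinates of $z$ vanish. For a multiple $N$ of $p$, let $D_F$ be the set of $y$ for which all coordinates of $z$ lie in $[-N/2,N/2)$. This set is $\Lambda_F$-invariant and lies within bounded distance of $\pi_F(W)$. It is a fundamental domain for the group $T_F$ of translations by multiples of $N$ in the unselected coordinates. We choose the sets $D_F$ to be $W_0$-equivariant, with $N$ so large that $D_F$ contains the $(r+2)$-neighbourhood of $\pi_F(W)$.

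For a vertex $x$, let $\cD(x)=\{F:\pi_F(x)\notin D_F\}$, and call $x$ \emph{reduced} if $\cD(x)$ is empty. By Lemma~\ref{lem:slide}(i) we can slide $x$ along $\cD(x)$, moving each $\pi_F(x)$ into $D_F$ by an element of $T_F$. Call the result $\red(x)$. Lemma~\ref{lem:slide}(ii), Theorem~\ref{thm:depth} and Lemma~\ref{lem:affine}(iv) give the following.

\begin{lem}\label{lem:red}
The map $\red$ is a $W_0$-equivariant retraction onto the set of reduced vertices, and $W_0$ has finitely many orbits on this set. If $Y$ is admissible with constant $r$, then $\red(Y)\subseteq Y$.\qed
\end{lem}

\section{New walls}\label{sec:walls}

In this section we build the objects that replace the hyperplanes of $X$. We first show how to stop a hyperplane from cutting a given affine subgroup. We then show how to cut an affine subgroup in any rational direction.

A \emph{cut} is a non-empty set $E$ of edges that contains an even number of edges of every square. As $X$ is simply connected, a cut divides the vertices into two \emph{sides}, such that $E$ is the set of edges joining them. Given a linear form $\xi$ on $\Z^k$, we say that $E$ \emph{splits $F$ along $\xi$} if, for some $C$, the vertices with $\xi\pi_F>C$ lie on one side and those with $\xi\pi_F<-C$ lie on the other.

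For $H\leq W$, an $H$-invariant subcomplex $Z$ is \emph{$H$-finite} if $H$ has finitely many orbits on $Z\cap Wx$ for every vertex $x$. Equivalently, each vertex lies in $gZ$ for finitely many cosets $gH$. Since $X$ is locally finite, bounded neighbourhoods of $H$-finite subcomplexes are $H$-finite.

\subsection{Absorbing affine subgroups}

\begin{defn}
A \emph{fence} is a pair $(E,Y)$, where $Y$ is a convex subcomplex containing a chamber and $E$ is a cut contained in $Y$, such that the following hold.
\begin{enumerate}[label=(F\arabic*)]
\item $Y$ is $H$-finite, where $H$ is the stabiliser of $(E,Y)$ in $W_0$.
\item There is $n_0\geq1$ such that, for all $F\in\cF$, each side of the box $\pi_F(Y)$ equals $\Z$ or has length less than $n_0$, and each element of $n_0\Lambda_F$ preserving this box preserves $(E,Y)$.
\end{enumerate}
The fence is \emph{full} or \emph{admissible} if $Y$ is.
\end{defn}

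For example, the edges dual to a hyperplane $\mu$, together with its carrier, form a fence. Indeed, the box has one side of length $1$ and all others equal to $\Z$ if $\mu$ belongs to $F$. It is $\Z^k$ if $\mu$ belongs to $F^\perp$, and it has diameter at most $L$ otherwise.

\begin{prop}[Absorption]\label{prop:absorb}
Let $(E,Y)$ be a fence with stabiliser $H$ in $W_0$, and let $D\geq0$. Let $\cA\subseteq\cF$ be an $H$-invariant set of pairwise non-orthogonal subgroups whose boxes $\pi_F(Y)$ are unbounded. Then there is a fence $(E',Y')$ with $Y\subseteq Y'$ and $E'\cap Y=E$, and with the following properties.
\begin{enumerate}
\item If $\pi_F(Y')$ is unbounded, then, after translating $F$ by an element of $W_0$ preserving $Y'$, one of the following holds: $F\in\cA$ and $\pi_F(Y')=\Z^k$; or $F\notin\cA$ and the boxes $\pi_F(Y')$, $\pi_F(Y)$ have the same unbounded sides.
\item Every vertex of $Y'\setminus Y$ is separated from $Y$ by a hyperplane belonging to a member of $\cA$.
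\item If $y\in Y$ and $x$ is an endpoint of an edge in $E'\setminus E$, then $d_F(x,y)>D$ for some $F\in\cA$.
\end{enumerate}
\end{prop}

\begin{proof}
We attach fibres to $Y$, and then glue translates of the result along these fibres.

\smallskip\noindent\textbf{Attaching fibres.}
For each $F\in\cA$ choose an $F$-fibre meeting $Y$, and let $Y^+$ be the convex hull of $Y$ and these fibres. The hyperplanes crossing $Y^+$ are those crossing $Y$ and those belonging to members of $\cA$. So $Y^+$ is $H$-invariant. For $F\in\cA$, the subcomplex $Q_F=Y^+\cap P_F$ is a union of $F$-fibres and is $\Lambda_F$-invariant. Put $e_F(x)=d(\pi_Fx,\pi_FY)$. We claim that, for vertices $x\in Y^+$ and distinct $F,F'\in\cA$,
\begin{equation}\label{eq:plus}
x\in Q_{F'}\Rightarrow e_F(x)\leq L,\qquad x\notin Q_F\Rightarrow e_F(x)\leq2L,\qquad d(x,Y)\leq\nu\max_{F\in\cA}e_F(x).
\end{equation}
The first statement holds by Lemma~\ref{lem:affine}(ii), since $P_{F'}$ meets $Y$. For the second, take a hyperplane separating $x$ from $P_F$. It crosses $Y^+$, so it crosses $Y$ or some $Q_{F'}$ with $F'\neq F$. Now apply Lemma~\ref{lem:affine}(i).

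For the third we use the following observation. Suppose that $\mu'$ belongs to $F\in\cA$ and that $\mu$ separates $\mu'$ from $Y$. Then $\mu$ crosses $P_F$ and does not cross $\mu'$, so $\mu$ also belongs to $F$. Hence nested chains of hyperplanes separating $x$ from $Y$ have at most $\max e_F(x)$ members. Pairwise crossing sets have at most $\nu$ members, and Dilworth's theorem gives the bound.

Call $x\in Y^+$ \emph{shallow} if $e_F(x)\leq2L+\nu$ for all $F\in\cA$. By \eqref{eq:plus}, any other vertex of $Y^+$ lies in exactly one $Q_F$, and this $Q_F$ contains its star in $Y^+$.

\smallskip\noindent\textbf{Gluing.}
Let $n$ be a multiple of $n_0[W:W_0]$ with $n>n_0+D+5L+2\nu$. Let $H'\leq W_0$ be generated by $H$ and the groups $n\Lambda_F$ for $F\in\cA$. Put $Y'=H'Y^+$ and $E'=H'E$.

Take a \emph{copy} of $gY^+$ for each coset $gH\subseteq H'$. For $F\in\cA$ and $\lambda\in n\Lambda_F$, glue the copies indexed by $gH$ and $g\lambda H$ along $gQ_F$. This gives a connected complex $\widehat Y$ with a natural map onto $Y'$, injective on each copy.

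If $\lambda\in n\Lambda_F\setminus H$, then by (F2) it shifts some bounded side of $\pi_F(Y)$ by at least $n$. Therefore
\begin{equation}\label{eq:far}
x\in Q_F\text{ is shallow in the copy }\lambda Y^+\quad\Longrightarrow\quad e_F(x)>D+3L+\nu.
\end{equation}
So, among the copies glued along $Q_F$, a vertex of $Q_F$ is shallow in at most one. A copy in which it is not shallow takes part in no other gluing at this vertex. It follows that each vertex of $\widehat Y$ is shallow in at most one copy. Its star in $\widehat Y$ is its star in that copy, or in any copy containing it if it is shallow in none.

Hence $\widehat Y\to X$ is a local isometry. So it is injective, and $Y'$ is convex. Vertices of $Y$ are shallow, so the subcomplexes $gY$ are pairwise disjoint for distinct cosets $gH$. Thus $E'$ is a disjoint union of cuts, hence a cut, and $E'\cap Y=E$.

An edge of $Y'$ leaving $Y$ lies in $Y^+$, which gives (ii). For (iii), a geodesic from $y$ to $x$ lies in $Y'$, and it stays in $Y^+$ until it reaches a vertex that is shallow in another copy. Apply \eqref{eq:far} to that vertex.

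\smallskip\noindent\textbf{Condition (F1).}
Fix a vertex $x$. Every vertex of $Y'\cap Wx$ has an $H'$-translate $x'$ in $Y^+$. If $x'$ is not shallow, then it lies in some $Q_F$. The group $n\Lambda_F$ has boundedly many orbits on $\pi_F(W)$, and $\pi_F(W)$ meets $\pi_F(Y)$. So after a further translation, $e_F(x')$ is bounded in terms of $n$ and $d(x,W)$. In either case \eqref{eq:plus} puts $x'$ in a fixed neighbourhood of $Y$, which is $H$-finite.

\smallskip\noindent\textbf{Conditions (F2) and (i).}
Let $G\in\cF$ satisfy $\diam\pi_G(Y')>L$, and let $U$ be a non-empty intersection of $Y'$ with a $G$-fibre. Then $U$ is connected and $\pi_G(U)=\pi_G(Y')$. Translating by $H'$, we may assume that $U$ meets $Y^+$. If $U$ contains a vertex shallow in some copy, we may also assume that this copy is $Y^+$.

If $G\in\cA$, then $\pi_G(Y')=\Z^k$ and $n\Lambda_G\leq H'$, as required. Otherwise $\diam\pi_F(U)\leq L$ for all $F\in\cA$. By \eqref{eq:far}, no vertex of $U\cap Y^+$ is shallow in another copy, so each has its star in $Y^+$. Hence $U\subseteq Y^+$ and $\pi_G(Y')=\pi_G(Y^+)$.

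Each side of this box extends the corresponding side of $\pi_G(Y)$ by at most $1$ at each end. Indeed, otherwise the observation above would give two parallel hyperplanes belonging both to $G$ and to a member of $\cA$. In particular, an element of $n\Lambda_G$ preserving one of the two boxes preserves the other, and so lies in $H$. This proves (i), and (F2) with constant $n$.
\end{proof}

\begin{cor}\label{cor:fences}
Let $\mu$ be a hyperplane and let $D\geq0$.
\begin{enumerate}
\item There is a full fence $(E',Y')$ with the following property: if a geodesic $\ell$ crosses $\mu$ and $\diam\pi_F(\ell)\leq D$ for all $F\in\cF$, then $\ell$ contains exactly one edge of $E'$.
\item If $\mu$ lies in the family of a selected coordinate of $F$, then some admissible fence splits $F$ along this coordinate.
\end{enumerate}
\end{cor}

\begin{proof}
Let $(E,Y)$ be the fence of $\mu$. Affine subgroups sharing a hyperplane are not orthogonal. For (i), apply Proposition~\ref{prop:absorb} to the set of all affine subgroups to which $\mu$ belongs.

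For (ii), let $\cA$ consist only of those in which the coordinate of $\mu$ is unselected. The resulting fence $(E',Y')$ is admissible. Suppose that a vertex of $P_F$ lies in $Y'\setminus Y$. It is separated from $Y$ by a hyperplane $\mu'$ of some $F'\in\cA$. This hyperplane crosses $P_F$ but not $\mu$, so $\mu$ and $\mu'$ are parallel and belong to both $F$ and $F'$. This is impossible. Hence $Y'\cap P_F=Y\cap P_F$, and so $\pi_F(Y')=\pi_F(Y)$. Thus the two half-spaces on which the coordinate of $\mu$ is very large or very small miss $Y'$. They are joined by a path in $P_F$ with exactly one edge in $E'$.
\end{proof}

\subsection{Splitting in a prescribed direction}

If a cut splits $F$ along a form that is not a coordinate, then its convex hull may contain all of $P_F$, and need not be $H$-finite. We allow for this as follows.

\begin{defn}\label{defn:wall}
A \emph{wall} consists of a cut $E$, a connected subcomplex $Z$ containing $E$ (the \emph{core}), a convex subcomplex $Y$ containing a chamber, a set $\cT\subseteq\cF$, and a non-constant affine function $\xi_F\colon\Z^{k_F}\to\Z$ for each $F\in\cT$. We view $\xi_F$ as a function on $X$ by means of $\pi_F$. We require the following, for some constant $C$.
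\begin{enumerate}[label=(W\arabic*)]
\item $Z$ is $H$-finite, where $H$ is the stabiliser of all these data.
\item $Y=Z\cup\bigcup_{F\in\cT}P_F$. Each $\xi_F$ is $C$-Lipschitz, and a vertex of $Y$ satisfies $|\xi_F|>C$ if and only if it lies in $P_F\setminus Z$.
\end{enumerate}
The wall is \emph{full} if $Y$ is. A fence is regarded as a wall with $Z=Y$ and $\cT=\varnothing$.
\end{defn}

\begin{prop}\label{prop:diagonal}
Let $F\in\cF$ and let $\xi\colon\Z^k\to\Z$ be a surjective linear form. Then there is a full wall that splits $F$ along $\xi$, such that the linear part of each of its functions $\xi_{F'}$ is a $W_0$-translate of $\xi$.
\end{prop}

\begin{proof}
We build a fence that meets $P_F$ in a periodic family of level sets of $\xi$, make it full, and then keep a single period.

Choose a chamber $o\in P_F$, and coordinates with $\pi_F(o)=0$. Write $\xi(y)=\sum c_jy_j$ and $\kappa=\sum|c_j|$. Let $q$ be the number of $W_0$-orbits in $\cF$, and put
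\[
\rho_0=\kappa|\cC|,\qquad\rho=\rho_0+2qL\kappa,\qquad C=\rho+\kappa(L+2\nu).
\]
Let $m>2C+\kappa$ be a multiple of $p$, and write $\|t\|$ for the distance from $t$ to $m\Z$.

\smallskip\noindent\textbf{Step 1: a periodic fence.}
Fix a family $j$ of $F$. Let a label $a$ act on $\Z$ by swapping $i$ and $i+1$ whenever the hyperplane of this family between the coordinates $i$ and $i+1$ has label $a$, and by fixing all other integers. By Lemma~\ref{lem:labels}, this is an involution commuting with translation by $p$. Moreover, of two commuting labels at least one acts trivially.

Let $u_j(x)$ be the result of applying to $0$, in order, the labels along an edge path from $o$ to $x$. It does not depend on the path, since $X$ is simply connected. On $P_F$ the function $u_j$ is the $j$-th coordinate, because the other hyperplanes of $P_F$ cross those of the $j$-th family, and so their labels act trivially. Put $h=\sum c_ju_j$. Then $h$ is $\kappa$-Lipschitz and agrees with $\xi\pi_F$ on $P_F$.

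Reading labels along paths from $o$ to $go$ gives, for each $j$, a right action of $W_0$ on $\Z/m\Z$. Let $W_1\leq W_0$ be the finite index subgroup fixing $0$ in all these actions. For $g\in W_1$ we have $u_j(gx)=u_j(go)+u_j(x)$. So $h\circ g-h$ is a constant in $m\Z$.

Call a hyperplane a \emph{barrier} if it is a $W_1$-translate of a hyperplane that borders $P_F$ at a vertex with $\|h\|>\rho_0$. By Lemma~\ref{lem:labels}(iii), no barrier crosses $P_F$. The same lemma and the inequality $p>|\cC|$ show that each $u_j$ varies by at most $|\cC|$ on the carrier of a barrier. Hence $\lfloor h/m\rfloor$ is constant on such a carrier.

Let $Y$ be the convex subcomplex spanned by the vertices not separated from $o$ by a barrier. It contains $P_F$. Let $E$ be the set of edges of $Y$ along which $\lfloor h/m\rfloor$ changes. No barrier crosses a square containing an edge of $E$, so such a square lies in $Y$. Hence $E$ is a cut.

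An element $g\in W_1$ with $gY\cap Y\neq\varnothing$ preserves $(E,Y)$, which gives (F1). For (F2), choose $n$ with $n\Lambda_G\leq W_1$ for all $G\in\cF$. If $\diam\pi_G(Y)>L$, then $Y$ meets a $G$-fibre, and $\pi_G(Y)$ is a box cut out by the barriers belonging to $G$. The set of these barriers is $n\Lambda_G$-invariant, so each side is $\Z$ or is uniformly bounded. An element of $n\Lambda_G$ preserving the box preserves $Y\cap P_G$, and hence $(E,Y)$. Thus $(E,Y)$ is a fence.

If $x\in Y\setminus P_F$, then some hyperplane that is not a barrier borders $P_F$ at the gate of $x$. So $\|\xi\pi_F\|\leq\rho_0$ on $Y\setminus P_F$.

\smallskip\noindent\textbf{Step 2: a full fence.}
We apply Proposition~\ref{prop:absorb} once for each $W_0$-orbit in $\cF$. Each time, $\cA$ consists of the members of that orbit whose current box is neither bounded nor the whole of $\Z^k$. They are pairwise non-orthogonal by Lemma~\ref{lem:labels}(iv). By Proposition~\ref{prop:absorb}(i) and (F2), the final fence is full.

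Consider one round, passing from $Y$ to $Y'$. Since $P_F\subseteq Y$, no $G\in\cA$ is equal or orthogonal to $F$. So $\diam\pi_F(P_G)\leq L$. Also $\pi_G(P_F)$ is bounded, so $P_G$ contains a vertex of $Y\setminus P_F$. A vertex of $Y'\setminus Y$ is separated from $P_F$ by a hyperplane of some $G\in\cA$. By Lemma~\ref{lem:affine}(i), its $\pi_F$-image is therefore within $2L$ of $\pi_F(Y\setminus P_F)$.

From now on $(E,Y)$ denotes the final fence, and $H$ its stabiliser in $W_0$. The set $E\cap P_F$ has not changed, and $\|\xi\pi_F\|\leq\rho$ on $Y\setminus P_F$.

\smallskip\noindent\textbf{Step 3: one period.}
An element of $H\cap N_F$ acts on $\Z^k$ by a translation preserving the set of edges along which $\lfloor\xi/m\rfloor$ changes. As $\xi$ is surjective, it shifts $\xi$ by a multiple of $m$. So for $G=gFg^{-1}$ with $g\in H$, the function $\eta_G=\xi\pi_Fg^{-1}$ is well defined up to adding a constant in $m\Z$. Let $\mathcal O$ be the set of these subgroups $G$; they are pairwise non-orthogonal. For distinct $G,G'\in\mathcal O$ we have
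\begin{equation}\label{eq:neck}
\|\eta_G\|\leq\rho\ \text{ on }Y\setminus P_G\text{ and on }E,\qquad\|\eta_G\|\leq\rho+\kappa L\ \text{ on }P_{G'}.
\end{equation}

Let $Y^\circ$ be spanned by the vertices of $Y$ at which $\|\eta_G\|\leq C$ for all $G\in\mathcal O$, and let $Z$ be its component containing $o$. Let $\cT$ be the set of $G\in\mathcal O$ such that $P_G$ meets $Z$. Since $m>2C+\kappa$, for $G\in\cT$ there is a representative $\xi_G$ of $\eta_G$ with $|\xi_G|\leq C$ on $Z$. Put
\[
E^*=E\cap Z,\qquad Y^*=Z\cup\bigcup_{G\in\cT}P_G.
\]
We check that these data form a wall.

The band $\{|\xi|\leq C\}\subseteq\Z^k$ is connected: as $C\geq\kappa$, the steps of a geodesic between two of its points can be reordered so as to stay inside it. So \eqref{eq:neck} shows that $Z\cap P_G=\{x\in P_G:|\xi_G(x)|\leq C\}$ for $G\in\cT$. It also shows that $|\xi_G|\leq C$ on $P_{G'}$ for all other $G'\in\cT$. This is (W2). Translates of $Z$ under $H$ are equal or disjoint, and $Y$ is $H$-finite, which gives (W1).

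Let $x\in Z$. If the star of $x$ in $Y$ is not contained in $Z$, then $\|\eta_G\|>C-2\nu\kappa\geq\rho$ on all of it, for some $G\in\mathcal O$. By \eqref{eq:neck} it then lies in $P_G$ and contains no edge of $E$, and $G\in\cT$. So $x$ has the same star in $Y^*$ as in $Y$. A square containing two edges of $E$ lies in $Y$ by convexity, so it follows that $E^*$ is a cut. A vertex of $Y^*\setminus Z$ lies in $P_G$ for just one $G\in\cT$, and its star in $Y^*$ is its star in $P_G$. Hence $Y^*$ is connected and locally convex, and so convex.

To see that $Y^*$ is full, let $F'\in\cF$, and suppose that $\diam\pi_{F'}(Y^*)$ exceeds both $L$ and the fullness constant of $Y$. Take an $F'$-fibre $U$ meeting $Y^*$; it lies in $Y$. If $U$ misses $Z$, then the connected set $U\cap Y^*$ lies in a single $P_G$ with $G\in\cT$. By Lemma~\ref{lem:affine}(ii), $F'$ is equal or orthogonal to $G$, so $U\subseteq P_G$. If $U$ meets $Z$ and lies in some $P_G$ with $G\in\mathcal O$, then $G\in\cT$. In the remaining case, \eqref{eq:neck} and Lemma~\ref{lem:affine}(ii) give $U\subseteq Y^\circ$, and so $U\subseteq Z$. Thus $U\subseteq Y^*$ in all cases.

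Finally, $\xi_F=\xi\pi_F$. The sets $\{\xi_F>C\}$ and $\{\xi_F<-C\}$ span connected subgraphs of $X$, since $\xi_F$ is constant on a geodesic from any vertex to its gate in $P_F$. They miss $Z$, so each lies on one side of $E^*$. These sides differ, because $E^*\cap P_F$ consists of the edges joining $\{\xi_F<0\}$ to $\{\xi_F\geq0\}$.
\end{proof}

\section{Cubulation}\label{sec:cub}

Let $\Gamma\leq W$ have finite index, and let $\cW$ be a union of finitely many $\Gamma$-orbits of walls. We apply Sageev's construction \cite{Sag,Rol,HrW}, with the convention that two walls are \emph{transverse} if their cores meet.

Precisely, for sides $\mathfrak h,\mathfrak h'$ of walls with cores $Z,Z'$, write $\mathfrak h<\mathfrak h'$ if $\mathfrak h\cup Z\subseteq\mathfrak h'\setminus Z'$. This is a partial order reversed by complementation. Cores are connected and contain their cuts, so two distinct walls have comparable sides exactly when their cores are disjoint. Each vertex of $X$ defines an ultrafilter on this poset. By (W1), any two of these ultrafilters differ on finitely many walls. The ultrafilters at finite distance from them are the vertices of a CAT(0) cube complex $K(\cW)$, on which $\Gamma$ acts. Its hyperplanes correspond to the walls, and edges at a vertex span a cube exactly when their walls are pairwise transverse.

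\subsection{Geometric actions}

A \emph{frame} assigns to each $F\in\cF$ a decomposition of $\Lambda_F\otimes\Q$ as a direct sum of lines. A wall \emph{follows} the frame if the linear part of each of its functions $\xi_F$ is proportional to $\langle\lambda,\cdot\rangle$ for some $\lambda$ in one of these lines. Here $\langle\cdot,\cdot\rangle$ is the standard inner product on $\Q^k$. Fences follow every frame.

\begin{prop}\label{prop:cocompact}
Suppose that $\cW$ consists of admissible fences, or that it consists of full walls following a common frame. Then $\Gamma$ acts cocompactly on $K(\cW)$.
\end{prop}

\begin{proof}
Take finitely many pairwise transverse walls, with data $Z_i$, $Y_i$, $\cT_i$ and $\xi_{i,F}$. We will find a vertex in a fixed set $X_r$ at uniformly bounded distance from all the $Z_i$. By Theorem~\ref{thm:depth} and (W1), there are then finitely many $\Gamma$-orbits of such collections. Hence $K(\cW)$ is finite-dimensional and has finitely many orbits of maximal cubes.

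The subcomplexes $Y_i$ pairwise intersect and are uniformly admissible. By the Helly property and Lemma~\ref{lem:red}, they contain a common reduced vertex $x$. For fences, this finishes the proof.

In the second case, let $C$ bound the fullness constants and the constants in Definition~\ref{defn:wall}. Let $\cD$ be the set of $F$ such that $F\in\cT_i$ and $|\xi_{i,F}(x)|>C+C(C+L)$ for some $i$. Take such $F$ and $i$. Then $x\in P_F$ by (W2). Every $Y_j$ contains $x$ and meets $Z_i$, so $\diam\pi_F(Y_j)>C+L$. Thus every $Y_j$ contains the $F$-fibre through $x$.

Let $F'\in\cD$ be another subgroup, with corresponding index $j$. By Lemma~\ref{lem:affine}(ii), we have $|\xi_{j,F'}|>C$ on the $F$-fibre through $x$. So this fibre lies in $P_{F'}$, and $F$ is orthogonal to $F'$. We can therefore slide $x$ along $\cD$ without leaving any $Y_j$.

Fix $F\in\cD$, and consider the functions $\xi_{j,F}$ for those $j$ with $F\in\cT_j$. If two of them correspond to the same line of the frame, then their bands $\{|\xi_{j,F}|\leq C\}$ are parallel, and they meet because the cores do. Linear parts corresponding to distinct lines are linearly independent on $\Lambda_F$. Up to the action of $W$, only finitely many linear parts occur. Hence all these functions are uniformly bounded at some point $y_F\in\pi_F(W)$.

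Slide $x$ to the vertex $x'$ with $\pi_F(x')=y_F$ for all $F\in\cD$. By Lemma~\ref{lem:slide}(ii), all depths of $x'$ and all values $\xi_{j,G}(x')$, for $G\in\cT_j$, are uniformly bounded. If $x'\notin Z_j$, then $x'\in P_G$ for some $G\in\cT_j$. By (W2), boundedly many steps along a coordinate line of $P_G$ then lead to $Z_j$.
\end{proof}

\begin{prop}\label{prop:proper}
Let $\cW$ be as in Proposition~\ref{prop:cocompact}. Suppose that each $F\in\cF$ is split by walls of $\cW$ along linear forms that span the dual of $\Lambda_F\otimes\Q$. Then, after finitely many orbits of full fences are added to $\cW$, the action of $\Gamma$ on $K(\cW)$ is geometric.
\end{prop}

\begin{proof}
There are finitely many $\Gamma$-orbits in $\cF$, and we can translate the walls splitting $F$ by $\Gamma\cap\Lambda_F$. So there is $D$ with the following property. If $y,y'\in\Z^{k_F}$ are within $L$ of $\pi_F(W)$ and $d(y,y')>D$, then some wall separates $\pi_F^{-1}(y)$ from $\pi_F^{-1}(y')$. For this $D$, add the orbits of the fences given by Corollary~\ref{cor:fences}(i), one for each $\Gamma$-orbit of hyperplanes. The action is still cocompact, so it remains to show that vertex stabilisers are finite.

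Let $g\in\Gamma\cap W_0$ be non-trivial. It fixes no vertex of $X$, and none of its powers swaps the sides of a hyperplane. By Haglund's theorem \cite{Hgl}, such an element translates along a bi-infinite combinatorial geodesic $\ell$. We claim that some wall has the two ends of $\ell$ on opposite sides.

Suppose first that, for some $F$, a ray of $\ell$ lies in $P_F$ and $\pi_F(\ell)$ is not a point. By Lemma~\ref{lem:affine}(iii), a power of $g$ normalises $F$. It acts on $\Z^k$ by an element of $\Lambda_F$, which is non-zero because each coordinate is monotone along $\ell$. One of the given forms does not vanish on this element, and the claim follows.

Otherwise, consider any $F$ for which $\pi_F(\ell)$ is not a point. Each end of $\ell$ lies in a half-space disjoint from $P_F$. By Lemma~\ref{lem:affine}(i), $\pi_F$ is eventually constant on each end, with value within $L$ of $\pi_F(W)$. If $\diam\pi_F(\ell)>D$ for some $F$, the claim follows from the choice of $D$. If not, it follows from Corollary~\ref{cor:fences}(i).

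The cut of this wall meets $\ell$ in a finite non-empty set. So its $\langle g\rangle$-translates are distinct, and the number of walls separating a vertex $x\in\ell$ from $g^nx$ tends to infinity. Thus $g$ fixes no vertex of $K(\cW)$. As $W_0$ has finite index, vertex stabilisers are finite.
\end{proof}

\begin{thm}\label{thm:frame}
If a finite index subgroup $\Gamma\leq W$ preserves a frame, then $\Gamma$ is cocompactly cubulated.
\end{thm}

\begin{proof}
Take one subgroup $F$ in each $\Gamma$-orbit in $\cF$. For each line $\Q\lambda$ of the frame at $F$, apply Proposition~\ref{prop:diagonal} to a surjective form proportional to $\langle\lambda,\cdot\rangle$. By Lemma~\ref{lem:labels}(iv), we could transport these lines by $W_0$, but we need the result to agree with the given frame. To ensure this, run Step~3 of that proof with the finite index subgroup $H\cap\Gamma$ in place of $H$. The argument is unchanged, and all the linear parts are then $\Gamma$-translates of the given form. The $\Gamma$-translates of the resulting walls are full and follow the frame, so Proposition~\ref{prop:proper} applies.
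\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}, \textup{(v)$\Rightarrow$(i)}]
Recall that $\widetilde A_3=\widetilde D_3$. In each of the listed types, $F$ acts on $\Lambda_F\otimes\Q$ by signed permutations of a basis. The group $F^\perp$ acts trivially, so the coordinate axes are permuted by $N_F$. Choosing such axes in one member of each conjugacy class, and transporting them, gives a $W$-invariant frame. Now apply Theorem~\ref{thm:frame}.
\end{proof}

\subsection{Specialness}

For a cocompact convex subcomplex, the next lemma would follow from canonical completion. An admissible subcomplex need not be cocompact, so we first use $\red$ to wrap up its deep parts.

\begin{lem}\label{lem:sep}
Let $H\leq W_0$, and let $Y$ be an admissible $H$-finite subcomplex.
\begin{enumerate}
\item There is a finite index subgroup $\Gamma_Y\leq W_0$ such that every $g\in\Gamma_Y$ with $gY\cap Y\neq\varnothing$ lies in $H$.
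\item If a hyperplane $\mu$ does not cross $Y$, then there is a finite index subgroup of $W_0$ under which no translate of $\mu$ crosses $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
For a vertex $x\in Y$, call a label $a$ \emph{available} at $x$ if an edge of $Y$ at $x$ carries it. Let $xa$ be the other endpoint of this edge, and put $xa=x$ if $a$ is not available. By Lemma~\ref{lem:labels}(i) and convexity, labels act by involutions and commuting labels act by commuting maps. Also, if $b$ equals or commutes with $a$, then $a$ is available at $x$ if and only if it is available at $xb$.

Define $\red$ using a constant $r\geq L$ for which $Y$ is admissible, and let $\Omega$ be the set of reduced vertices of $Y$. We claim that
\begin{equation}\label{eq:wrap}
\red(xa)=\red(\red(x)a)
\end{equation}
if $a$ is available at $x$, or if $d(x,\Omega)\leq1$. We also claim that, in the latter case, the same labels are available at $x$ and at $\red(x)$.

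Indeed, all edges at $x$ lie in $P=P_{\cD(x)}$, by Lemma~\ref{lem:slide}(i). Let $\tau\in\prod_{F\in\cD(x)}T_F$ be the automorphism of $P$ taking $x$ to $\red(x)$. It preserves $Y\cap P$ by admissibility, and it preserves labels because $p$ divides $N$. By Lemma~\ref{lem:slide}(ii), it satisfies $\red\circ\tau=\red$. This deals with available labels. If $d(x,\Omega)\leq1$, then for each $F\in\cD(x)$ the point $\pi_F(\red x)$ is adjacent to a point outside $D_F$. So $\dep_F(\red x)>L+1$, and all edges at $\red(x)$ lie in $P$ too. The claims follow.

For $x\in\Omega$ put $x\cdot a=\red(xa)$. By \eqref{eq:wrap}, we have $(x\cdot a)\cdot b=\red(xab)$. So the three properties in the first paragraph also hold for this action on $\Omega$. Fix a chamber $o\in Y$. For any vertex $x\in X$, let $\theta(x)\in\Omega$ be the result of applying to $o$ the labels along a path from $o$ to $x$. This is independent of the path, and $\theta=\red$ on $Y$ by \eqref{eq:wrap}.

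The action of the labels commutes with that of $H$, and $H\backslash\Omega$ is finite by Lemma~\ref{lem:red}. Reading labels along paths from $o$ to $go$ gives a right action of $W_0$ on $H\backslash\Omega$. Let $\Gamma_Y$ be the stabiliser of $Ho$. Then $\theta(gx)\in H\theta(x)$ for all $g\in\Gamma_Y$ and all $x$.

(i) Suppose that $g\in\Gamma_Y$ and $x,gx\in Y$. Applying $\red$, we may assume that $x,gx\in\Omega$. Then $gx=\theta(gx)\in Hx$. As $W_0$ acts freely, $g\in H$.

(ii) Suppose first that $\mu$ is dual to an edge at a vertex $x\in Y$, and take $r$ so large that $x$ is reduced. Call a hyperplane \emph{active} if its label is available at $\theta(y)$ for a vertex $y$ of its carrier. This does not depend on $y$, and it is $\Gamma_Y$-invariant. Hyperplanes crossing $Y$ are active, whereas $\mu$ is not. So no $\Gamma_Y$-translate of $\mu$ crosses $Y$.

In general, replace $Y$ by the union of the stars of its vertices, and repeat until $\mu$ is dual to an edge at a vertex of $Y$. Each step keeps $Y$ convex, admissible, $H$-finite and not crossed by $\mu$.
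\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:virtual}]
Take $\Gamma=W_0$. By Corollary~\ref{cor:fences}(ii) and Proposition~\ref{prop:proper}, there is a collection $\cW$ of admissible fences such that $W_0$ acts geometrically on $K(\cW)$. The action is free, since $W_0$ is torsion-free.

For a fence $(E,Y)\in\cW$, apply Lemma~\ref{lem:sep}(i) to the group $H\leq W_0$ preserving the fence and each of its sides. No element of $\Gamma_Y$ swaps the sides of this fence, or takes it to a different fence transverse to it.

Next, suppose that the hyperplanes of $K(\cW)$ given by $(E,Y)$ and $(E',Y')$ osculate. Then $Y$ and $Y'$ are disjoint, so some hyperplane $\mu$ of $X$ separates them. By Lemma~\ref{lem:sep}(ii), there is a finite index subgroup $\Gamma_1\leq W_0$ such that no hyperplane in $\Gamma_1\mu$ crosses $Y$ or $Y'$. Only finitely many hyperplanes separate $Y$ from $Y'$. Intersecting $\Gamma_1$ with a congruence subgroup that distinguishes their roots, we may assume that $\mu$ is the only one of them in $\Gamma_1\mu$.

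Colour each vertex of $X$ by the parity of the number of hyperplanes in $\Gamma_1\mu$ that separate it from $Y$. Then $Y$ and $Y'$ are monochromatic, with different colours. The colouring is preserved by a subgroup $\Gamma_2\leq\Gamma_1$ of index at most $2$. Hence $gY'\cap Y=\varnothing$ for all $g\in\Gamma_2$. So no $\Gamma_2$-translate of $(E',Y')$ is equal or transverse to $(E,Y)$.

There are finitely many $W_0$-orbits of hyperplanes of $K(\cW)$, and of osculating pairs. Choose representatives, and let $\Gamma'$ be a finite index normal subgroup of $W_0$ contained in all the corresponding groups $\Gamma_Y$ and $\Gamma_2$. Then $\Gamma'\backslash K(\cW)$ is compact and special.
\end{proof}

\section{Affine subgroups of coarsely injective Coxeter groups}\label{sec:converse}

It remains to show that coarse injectivity passes to affine subgroups. The corresponding obstruction for hierarchically hyperbolic groups appears in \cite{AH,CCT}. For strongly quasiconvex subgroups of Helly groups, compare \cite[Theorem~1.4]{OV}. An affine subgroup need not be strongly quasiconvex, so we use centralisers instead.

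For a metric space $M$, let $\Delta(M)$ be the set of functions $f\colon M\to\mathbb R$ with $f(x)+f(y)\geq d(x,y)$ for all $x,y$. We need two known results.

\begin{thm}[Lang {\cite[Section~3]{Lang}}]\label{thm:lang}
If $M$ is injective, then there is a map $\varrho\colon\Delta(M)\to M$, equivariant under all isometries of $M$, such that $d(\varrho f,\varrho f')\leq\|f-f'\|_\infty$ and $d(\varrho f,x)\leq f(x)$ for all $f,f'\in\Delta(M)$ and $x\in M$.
\end{thm}

\begin{thm}[Hoda {\cite[Theorem~7.1]{Hoda}}]\label{thm:hoda}
The point group of a coarsely injective crystallographic group is conjugate to a group of signed permutation matrices.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:class}, \textup{(iv)$\Rightarrow$(v)}]
Let $W$ act metrically properly and coboundedly on an injective space $M$, and let $F\in\cF$. Let $A$ be the union of a finite generating set of $F^\perp$ and a finite generating set of $\Lambda_F$ that is invariant under conjugation by $F$. For large $r$, the set
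\[
M_r=\{x\in M:d(x,ax)\leq r\text{ for all }a\in A\}
\]
is non-empty and $F$-invariant.

We claim that $M_r$ is injective. Let $x_i\in M_r$ and $r_i\geq0$ satisfy $r_i+r_j\geq d(x_i,x_j)$ for all $i,j$. The function $f=\inf_i(d(x_i,\cdot)+r_i)$ lies in $\Delta(M)$, and $\|af-f\|_\infty\leq r$ for $a\in A$. By Theorem~\ref{thm:lang}, the point $\varrho f$ lies in $M_r$ and is within $r_i$ of each $x_i$. So $M_r$ is hyperconvex, which is equivalent to being injective.

Fix $o\in M$. Each point of $M_r$ is uniformly close to some $wo$, and then the elements $w^{-1}aw$, for $a\in A$, lie in a fixed finite set. So these $w$ lie in finitely many cosets of the centraliser of $A$, which therefore acts coboundedly on $M_r$. This centraliser normalises $F$, because $F$ is the smallest parabolic subgroup containing $\Lambda_F$. Hence it lies in the product of $F$ with the centre of $F^\perp$. Centres of Coxeter groups are finite, so $F$ acts coboundedly on $M_r$.

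Thus $F$ is coarsely injective. By Theorem~\ref{thm:hoda}, its point group is an irreducible reflection group of signed permutation matrices. Such a group is of type $B_n$ or $D_n$, where $D_3=A_3$. Hence $F$ is of type $\widetilde A_3$, $\widetilde B_n$, $\widetilde C_n$ or $\widetilde D_n$.
\end{proof}

\begin{thebibliography}{CCGHO25}

\bibitem[AH26]{AH} P.~Azuelos and M.~Hagen, \emph{Periodic quasiflats in hierarchically hyperbolic spaces}, preprint, arXiv:2608.01513.

\bibitem[BC08]{BC} M.~Baker and D.~Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. \textbf{1} (2008).

\bibitem[Cap06]{Cap} P.-E.~Caprace, \emph{Conjugacy of 2-spherical subgroups of Coxeter groups and parallel walls}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem[CM05]{CM} P.-E.~Caprace and B.~M\"uhlherr, \emph{Reflection triangles in Coxeter groups and biautomaticity}, J. Group Theory \textbf{8} (2005).

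\bibitem[CCT26]{CCT} C.~H.~Cashen, M.~Chu and J.~Tao, \emph{Hierarchical hyperbolicity of Coxeter groups}, preprint, arXiv:2611.17426.

\bibitem[CCGHO25]{CCGHO} J.~Chalopin, V.~Chepoi, A.~Genevois, H.~Hirai and D.~Osajda, \emph{Helly groups}, Geom. Topol. \textbf{29} (2025).

\bibitem[Dav08]{Dav} M.~W.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[HHP23]{HHP} T.~Haettel, N.~Hoda and H.~Petyt, \emph{Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity}, Geom. Topol. \textbf{27} (2023).

\bibitem[Hag14]{Hagen} M.~F.~Hagen, \emph{Cocompactly cubulated crystallographic groups}, J. Lond. Math. Soc. \textbf{90} (2014).

\bibitem[Hgl23]{Hgl} F.~Haglund, \emph{Isometries of CAT(0) cube complexes are semi-simple}, Ann. Math. Qu\'ebec \textbf{47} (2023).

\bibitem[HW08]{HW08} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008).

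\bibitem[HW10]{HW10} F.~Haglund and D.~T.~Wise, \emph{Coxeter groups are virtually special}, Adv. Math. \textbf{224} (2010).

\bibitem[Hod23]{Hoda} N.~Hoda, \emph{Crystallographic Helly groups}, Bull. Lond. Math. Soc. \textbf{55} (2023).

\bibitem[HrW14]{HrW} G.~C.~Hruska and D.~T.~Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. \textbf{150} (2014).

\bibitem[HV22]{HV} S.~Hughes and M.~Valiunas, \emph{Commensurating HNN-extensions: hierarchical hyperbolicity and biautomaticity}, arXiv:2203.11996.

\bibitem[Kra09]{Kra} D.~Krammer, \emph{The conjugacy problem for Coxeter groups}, Groups Geom. Dyn. \textbf{3} (2009).

\bibitem[Lan13]{Lang} U.~Lang, \emph{Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. \textbf{5} (2013).

\bibitem[MP09]{MP} E.~Mart\'inez-Pedroza, \emph{Combination of quasiconvex subgroups of relatively hyperbolic groups}, Groups Geom. Dyn. \textbf{3} (2009).

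\bibitem[Min12]{Min} A.~Minasyan, \emph{Hereditary conjugacy separability of right angled Artin groups and its applications}, Groups Geom. Dyn. \textbf{6} (2012).

\bibitem[NR03]{NR} G.~A.~Niblo and L.~D.~Reeves, \emph{Coxeter groups act on CAT(0) cube complexes}, J. Group Theory \textbf{6} (2003).

\bibitem[OV24]{OV} D.~Osajda and M.~Valiunas, \emph{Helly groups, coarsely Helly groups, and relative hyperbolicity}, Trans. Amer. Math. Soc. \textbf{377} (2024).

\bibitem[Rol98]{Rol} M.~Roller, \emph{Poc sets, median algebras and group actions}, Habilitation thesis, Regensburg, 1998.

\bibitem[Sag95]{Sag} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. \textbf{71} (1995).

\bibitem[She23]{She} S.~Shepherd, \emph{Imitator homomorphisms for special cube complexes}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem[Wis21]{Wise} D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

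\end{thebibliography}

\end{document}
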